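\documentclass[twoside]{article}\textheight 9in\textwidth 6.5in
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}\usepackage[linktocpage]{hyperref}
\newtheorem{thr}{Theorem}\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand\Kt{\mathrm{Kt}}\newcommand\MKtP{\mathrm{MKtP}}
\begin{document}

\title{On the Optimality of Exhaustive Search\\
       for Computing the Complexity Kt}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle\tableofcontents\vspace{1pc}

This paper proves that deciding whether $\Kt(x)\le s$ takes a deterministic
algorithm $2^s/s^{O(1)}$ steps, even for words of length polynomial in $s$.
The complexity $\Kt$ is understood as in \cite{ABKMR,AKRR}, with an arbitrary
efficient universal machine. The counting arguments come from {\sc Levin}'s
dissertation \cite{L71}. Other borrowed ideas are credited where they are used.

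\subsection*{Definitions and notation}
\addcontentsline{toc}{subsection}{Definitions and notation}

Words are binary and logarithms have base 2. We write $l(x)$ for the length
of $x$ and $x_i$ for its $i$-th digit, and put $x_{l(x)+1}=*$ (the \emph{end
mark}). A \emph{machine} is a deterministic multitape Turing machine; random
access to the input is allowed.

\begin{dfn}(\cite{ABKMR,AKRR}, after \cite{L84})
A word $d$ \emph{describes $x$ in time $t$} on a machine $M$ if, for every
$i=1,\dots,l(x)+1$, the computation $M(d,i)$ returns $x_i$ within $t$ steps.
The complexity $\Kt_M(x)$ is the least value of $l(d)+\lceil\log t\rceil$ over
all such $d,t$.\footnote
 {In \cite{ABKMR,AKRR} the machine is also given a symbol and says whether it
 equals $x_i$. Trying the three symbols converts one form into the other. This
 changes the complexity by $O(1)$, which Theorem~\ref{main} tolerates.}
\end{dfn}

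\begin{dfn} A machine $U$ is \emph{efficient} if there is a constant $\kappa$,
and for every machine $M$ a constant $c_M$, such that for all $x$
\begin{equation}\label{eff}
\Kt_U(x)\le \Kt_M(x)+\kappa\log(\Kt_M(x)+2)+c_M.
\end{equation}\end{dfn}

The usual universal machines, which lengthen descriptions by a constant and
simulate $t$ steps in time $O(t\log t)$ \cite{HS}, are efficient. The definition
also admits polylogarithmic slowdown and self-delimiting descriptions. We fix
any efficient $U$ and write $\Kt=\Kt_U$.

A \emph{$k$-program} is a word $d$ of length at most $k$, on which $U$ is allowed
$2^{k-l(d)}$ steps for each position. It \emph{prints} $x$ if it describes $x$ in
this time. Its \emph{answer} at position $i$ is the digit returned by $U(d,i)$
in the allowed time, or $0$ if no digit is returned. Thus $\Kt(x)\le k$ if and
only if some $k$-program prints $x$. A program prints at most one word. Hence
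\begin{equation}\label{vol}
\text{fewer than $2^j$ words are printed by $k$-programs of length less than $j$.}
\end{equation}

\section{Introduction}

\subsection{The problem of computing complexity}

One can decide whether $\Kt(x)\le s$ by running all $s$-programs. This takes
$2^s(s+l(x))^{O(1)}$ steps. Whether exhaustive search can be avoided in finding
shortest descriptions is an old question; see the survey by {\sc Trakhtenbrot}
\cite{T}. Sometimes it can. For complexity with a polynomial time bound,
{\sc Mazor} and {\sc Pass} \cite{MP} and {\sc Hirahara}, {\sc Ilango} and
{\sc Williams} \cite{HIW} constructed non-uniform circuits exponentially
smaller than the search.

For $\Kt$ the decision problem is called $\MKtP$. {\sc Allender}, {\sc Buhrman},
{\sc Kouck\'y}, {\sc van Melkebeek} and {\sc Ronneburger} \cite{ABKMR} showed
that it is complete for exponential time under non-uniform reductions. This
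gives no lower bound on running time, and they left open whether $\Kt$ can be
computed in polynomial time (see also \cite[Section 8]{LO}).

Part of the later work uses the form of $\Kt$ in which a program outputs the
whole word in one run. {\sc Hirahara} \cite{H} proved a lower bound against
P-uniform $\mathrm{ACC}^0$ circuits. {\sc Brandt} \cite{B} excluded linear time,
and quadratic time in models with linear-time universal simulation.
{\sc Ren} and {\sc Santhanam} \cite{RS} constructed an oracle with which $\Kt$
can be approximated within a factor $2+\varepsilon$ in polynomial time.
Superpolynomial bounds have been published for two different functions, the
randomized \cite{O} and the nondeterministic \cite{AKRR,GHLLO} analogues of $\Kt$.

\subsection{The main theorem}

We determine the time needed to compute $\Kt$, up to polynomial factors. The
lower bound survives a logarithmic error in the value.

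\begin{dfn} Let $C\ge0$, and let $D$ be a positive integer. A machine $A$ is a
\emph{$(C,D)$-estimator} if it halts on all words and, for every sufficiently
long $x$, with $\sigma=\lfloor l(x)^{1/D}\rfloor$, it accepts $x$ when
$\Kt(x)\le\sigma-C\log\sigma$ and rejects $x$ when $\Kt(x)>\sigma+C\log\sigma$.
\end{dfn}

\begin{thr}\label{main} For every efficient $U$ and every $C$ there is a constant
$b$ with the following property. If $D\ge b$ and $A$ is a $(C,D)$-estimator,
then for all sufficiently large $s$ the machine $A$ makes more than $2^s/s^b$
steps on some word of length at most $s^D$. \end{thr}

\begin{cor} a) No machine decides whether $\Kt(x)\le s$ in time
$2^{(1-\varepsilon)s}\,l(x)^{O(1)}$ with $\varepsilon>0$, or even in time
$2^s s^{-\omega(1)}\,l(x)^{O(1)}$.

b) $\MKtP\notin\mathrm P$. Moreover, $\MKtP\notin\mathrm{DTIME}(2^{n^\varepsilon})$
for some $\varepsilon>0$.

c) For every large $D$, the time necessary and sufficient to decide the set
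$\{x:\Kt(x)\ge l(x)^{1/D}\}$ on words of length at most $n$ is
$2^{n^{1/D}\pm O(\log n)}$. \end{cor}

\begin{proof} An algorithm for any of these problems yields a $(1,D)$-estimator.
The upper bound in c) is exhaustive search. \end{proof}

\begin{rem} The proof uses two features of Definition~1: time is counted for each
position separately, and nothing is required beyond the end mark. It does not
cover the whole-word form of $\Kt$. It is valid with every oracle, whereas
Section~4 shows that for the whole-word form even statement b) fails for some
oracle and some efficient machine. Nothing is claimed about randomized
algorithms, or about the particular threshold $l(x)/2$ used in \cite{ABKMR}.
\end{rem}

\subsection{The use of volume restrictions}

The dissertation \cite{L71} derives properties of complexity from bounds of the
form \eqref{vol}, which it calls volume restrictions. We use two of its
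arguments. In its Theorem 16, a word that belongs to many simple pairs receives,
by counting, a shorter description. Here a word with many simple extensions
will receive a faster one. In its Theorem 7, the candidates for a word are few,
and knowing their exact number tells a search when it has found them all. Here
this number will let a partial search recognize that it has succeeded.

Suppose that $A$ is a little faster than exhaustive search. We look for a simple
word that $A$ rejects. Section~2 constructs a word $\beta$ that has few simple
extensions and whose digits, taken singly, are cheap to compute. Given $\beta$,
one quickly finds a rejected extension of it. Computing all the digits of $\beta$
is, however, too expensive. We show that $\beta$ is a row of a table that occurs
in one of polynomially many long lists, each of which is cheap to produce.
Section~3 extracts the table from such a list. Finally, the lists are assigned
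to different positions of the word being described, and the first successful
search ends the word.

\section{Words with Few Simple Extensions}

In this section and the next we assume that Theorem~\ref{main} fails for $A$ at a
large $s$, and derive a contradiction.

\subsection{Parameters}

How large $s$ must be may depend on $U,C,D,A$. We write $O^*(T)$ for a bound
$Ts^{O(1)}$ that holds for large $s$ and whose exponent depends \emph{only on}
$U$. Simulating one step of $U$ with a clock, on a program of length at most $s$,
takes time $O^*(1)$. So does an arithmetic operation on numbers of $O(s)$ digits.

Let $c_0\ge\max(2,2C)$ be an integer, specified below, and let $b=135c_0$. Let $e$
be the least even integer with $e\ge c_0\log s$, and put
\[ q=s-34e. \]
Since $D\ge b$ and $s$ is large,
\begin{equation}\label{room}
2^s/s^b\le2^{q-100e},\qquad 2^{101e}\le q^{D-1}.
\end{equation}
By assumption, $A$ makes at most $2^s/s^b$ steps on each word of length at most
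$s^D$. To \emph{test} such a word is to run $A$ on it. Copying, comparing and
padding such words takes $s^{O(D)}$ steps, which is less than $2^{q-100e}$.
So a test, together with this preparation, takes time $O^*(2^{q-100e})$.

Put $n_k=(k+e/2)^D$. For $q\le k\le q+33e$, call $x$ a \emph{$k$-word} if
$n_k\le l(x)<n_{k+1}$. Such words are shorter than $s^D$, and
$n_{k+1}-n_k\ge q^{D-1}$. Since $C\log s\le e/2$, for every $k$-word $x$
\begin{equation}\label{test}
\Kt(x)\le k\ \Longrightarrow\ A\text{ accepts }x\ \Longrightarrow\ \Kt(x)\le k+e.
\end{equation}
Denote by $[y]_k$ the word $y$ followed by zeroes up to length $n_k$. This will be
applied only to words shorter than $2^{101e}$, so by \eqref{room} it is defined.

We shall construct four machines, in the proofs of Theorems \ref{census},
\ref{lists}, \ref{correct} and \ref{main}. A description for any of them consists
of the numbers $s,e,D$, which are at most $s$, and of $a\ge0$ further digits.
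Suppose that it describes $x$ in time $O^*(2^t)$, where $a+t\le s$. Then
\eqref{eff} gives $\Kt(x)\le a+t+O(\log s)$. The constant here depends only on
$U$, because the exponents in $O^*$ do, and because $c_M\le\log s$ for large $s$.
We take $c_0$ to be at least this constant. Then
\begin{equation}\label{rule}
\Kt(x)\le a+t+e.
\end{equation}

\subsection{A diagonal sequence}

Divide the positions $1,2,\dots$ into consecutive blocks of $q+1$ positions. Label
the blocks by the words $u$, taken in order of length and then lexicographically.
Consider the $(q+l(u))$-programs that begin with $u$. There are $2^{q+1}-1$ of
them, and the answers of each at the positions of block $u$ form a word of length
$q+1$. Fill block $u$ with the first word of this length that none of them gives.
Let $\beta_j$ consist of the blocks with $l(u)\le j$. It is a prefix of
$\beta_{j+1}$ and has length $(q+1)(2^{j+1}-1)$.

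\begin{thr}\label{diag} Let $j\le q$.

a) Any single digit of $\beta_j$ can be computed in time $O^*(2^q)$.

b) A $(q+j)$-program that prints an extension of $\beta_j$ has length less than
$j$. Hence fewer than $2^j$ extensions $x$ of $\beta_j$ have $\Kt(x)\le q+j$.
\end{thr}

\begin{proof} a) For each $\ell\le q$, block $u$ involves $2^\ell$ programs $ud$
with $l(d)=\ell$, and each is allowed $2^{q-\ell}$ steps per position. Running
them all takes $(q+1)^2\,2^q$ steps of $U$. Sorting the resulting words reveals
the first missing one.

b) A program of length at least $j$ begins with some $u$ of length $j$. Its
answers differ from $\beta_j$ in block $u$. The second assertion follows from
\eqref{vol}. \end{proof}

\subsection{The table of candidates}

Put $\beta=\beta_{28e}$ and $N=l(\beta)$.

\begin{dfn} A \emph{candidate} is a word $y$ of length $N$ that extends
$\beta_{2e}$ and is such that $A$ accepts $[y]_{q+e}$. The number of candidates
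is denoted by $c$. \end{dfn}

\begin{dfn} The \emph{row} of a $(q+2e)$-program is the word formed by its first
$N$ answers. The \emph{table} $m$ is the concatenation, in a fixed natural order,
of the rows of all $(q+2e)$-programs of length less than $2e$. \end{dfn}

The length $L=(2^{2e}-1)N$ of the table satisfies $L=O^*(2^{30e})$ and
$L\le2^{31e}$.

\begin{thr}\label{census} a) The word $\beta$ is a candidate.

b) Every candidate is a row of $m$. In particular, $c<2^{2e}$.

c) Any single digit of $m$ can be computed in time $O^*(2^{q+2e})$. \end{thr}

\begin{proof} a) By Theorem~\ref{diag}a, the numbers $s,e,D$ describe
$[\beta]_{q+e}$ in time $O^*(2^q)$. By \eqref{rule} this word has complexity at
most $q+e$, and by \eqref{test} it is accepted.

b) If $y$ is a candidate, then $[y]_{q+e}$ is printed by a $(q+2e)$-program, by
\eqref{test}. This program has length less than $2e$ by Theorem~\ref{diag}b, and
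its row is $y$.

c) A digit of $m$ is one answer of one $(q+2e)$-program. \end{proof}

\subsection{A fast program for the table}

For a word $u$ of length $100e$, let $H_u$ be the list that contains, for each
$(q+34e)$-program beginning with $u$, the word formed by its first $L$ answers.
Repetitions are allowed. These programs are the words $ud$ with $l(d)\le q-66e$,
and $ud$ is allowed $2^{q-66e-l(d)}$ steps per position. So $H_u$ has at most
$2^{q-65e}$ entries, and it can be produced in time $O^*(L\,2^{q-66e})$, which is
$O^*(2^q)$.

\begin{thr}\label{lists} The table $m$ occurs in at least one of the lists
$H_u$.\footnote
 {Describing the first word that an algorithm rejects is the usual form of
 Berry's paradox in this subject; cf.\ \cite{O,B}. That most words have fast
 near-optimal programs, for reasons of counting, was used for $\Kt$ by {\sc Liu}
 and {\sc Pass} \cite{LP}.}
\end{thr}

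\begin{proof} We claim that $A$ accepts $[mz]_{q+33e}$ for every $z$ of length
$100e$. Suppose not. Consider the machine that computes all of $m$, tests these
$2^{100e}$ words in turn, and returns the requested symbol of the first rejected
one. Computing $m$ takes time $O^*(L\,2^{q+2e})=O^*(2^{q+32e})$, and the tests take
$O^*(2^q)$. By \eqref{rule} the rejected word has complexity at most $q+33e$. This
contradicts \eqref{test}.

By \eqref{test} again, all these $2^{100e}$ distinct words are printed by
$(q+34e)$-programs. By \eqref{vol}, one of the programs has length at least
$100e$. Let $u$ be its prefix of length $100e$. The first $L$ answers of the
program form $m$, so $m$ occurs in $H_u$. \end{proof}

\section{Recovering the Table}

A list $H_u$ is much too long for its entries to be tested one by one. In this
section we shorten it to at most $q+1$ words. We use polynomially many tests, and
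compute directly only a small fraction of the digits of $m$.

\subsection{Correction of errors}

Put $\Delta=2^{8e}$. The \emph{distance} between two words of length $L$ is the
number of positions at which they differ.

\begin{thr}\label{correct} There is a procedure that transforms any word $y$ of
length $L$, in time $O^*(2^{q+24e})$, into a word $F(y)$ of the same length, so
that $F(y)=m$ whenever the distance from $y$ to $m$ is at most $\Delta$.
\end{thr}

\begin{proof} Let $P=2^{9e}$. For $1\le p\le P$ and $0\le\rho<p$, obtain
$y^{p,\rho}$ from $y$ by writing zeroes at all positions not congruent to $\rho$
modulo $p$. Let $\langle p,\rho\rangle$ consist of $p-1$ and $\rho$, each written
with $9e$ digits. Put
\[ W(y,p,\rho)=[\,\beta_{22e}\,\langle p,\rho\rangle\,y^{p,\rho}\,]_{q+21e}. \]
By Theorems \ref{diag}a and \ref{census}c, the word $W(m,p,\rho)$ is described by
$s,e,D$ and the $18e$ digits of $\langle p,\rho\rangle$ in time $O^*(2^{q+2e})$. By
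\eqref{rule} its complexity is at most $q+21e$. So $A$ accepts $W(m,p,\rho)$ for
all $p,\rho$.

Let $y\oplus i$ be $y$ with its $i$-th digit inverted. Call the position $i$
\emph{suspect} if $A$ accepts $W(y\oplus i,\,p,\,i\bmod p)$ for some $p\le P$. The
procedure finds the suspect positions, computes the digits of $m$ at them, and
substitutes these digits into $y$. The result is $F(y)$.

I. \emph{Running time.} Different pairs $(i,p)$ give different tested words.
Indeed, either the labels $\langle p,i\bmod p\rangle$ differ, or two different
positions of the same residue class have been inverted. Every accepted word
among them extends $\beta_{22e}$ and, by \eqref{test}, has complexity at most
$q+22e$. By Theorem~\ref{diag}b there are fewer than $2^{22e}$ suspect positions,
whatever $y$ is. Computing $m$ at these positions takes time $O^*(2^{q+24e})$.
Computing $\beta_{22e}$ once takes $O^*(2^{q+22e})$, and the $LP\le2^{40e}$ tests
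take $O^*(2^q)$.

II. \emph{Correctness.} Suppose that $y$ differs from $m$ exactly on a set $E$ of
at most $\Delta$ positions. It suffices to show that every $i\in E$ is suspect.
The least common multiple of $1,\dots,P$ is at least $2^P$ when $P\ge7$ \cite{N},
while
\[ 0<\prod_{j\in E,\ j\ne i}|j-i|\le L^\Delta\le2^{31e\Delta}<2^{2^e\Delta}=2^P. \]
Hence some $p\le P$ does not divide this product, and so divides none of its
factors.\footnote
 {Separating the elements of a small set by a small modulus is a standard device
 in hashing \cite{FKS}.}
Then $i$ is the only element of $E$ in its class modulo $p$. Therefore
$W(y\oplus i,p,i\bmod p)=W(m,p,i\bmod p)$, and this word is accepted.
\end{proof}

\subsection{Shortening a list}

\begin{thr}\label{short} There is a procedure that takes any list $H$ of at most
$2^{q-65e}$ words of length $L$ and outputs, in time $O^*(2^{q+24e})$, at most
$q+1$ words of length $L$. If $m$ occurs in $H$, then $m$ is among the words
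output.\footnote
 {The procedure is a variant of the majority vote method of {\sc Barzdin'} and
 {\sc Freivalds} \cite{BF}. For its use with queries about single digits, see
 \cite{He}.}
\end{thr}

\begin{proof} While the list is not empty, repeat the following. Find the word $y$
that has at each position the digit most frequent there in the current list,
taking $0$ in case of a tie. Then perform a round of one of two kinds.

1) Suppose that at some position more than a fraction $\Delta/(2L)$ of the entries
differ from $y$. Compute the digit of $m$ at this position, and delete the entries
that disagree with it. Each of the two digits occurs there in more than a
fraction $\Delta/(2L)$ of the entries, so more than this fraction is deleted.

2) Otherwise the average distance from the entries to $y$ is at most $\Delta/2$.
So at least half of the entries are within distance $\Delta$ of $y$. Delete all
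entries within this distance, and output $F(y)$.

The word $m$ can be deleted only in a round of the second kind, and then $F(y)=m$
by Theorem~\ref{correct}. Since the list is empty at the end, $m$ is output if it
was present.

The list initially has at most $2^q$ entries. So there are at most $q+1$ rounds of
the second kind, each computing one value of $F$. There are at most
$1+2Lq/\Delta=O^*(2^{22e})$ rounds of the first kind, each computing one digit of
$m$ in time $O^*(2^{q+2e})$. Finally, each round makes a constant number of passes
through the list, with $L$ counters on a separate tape. This takes
$O^*(L\,2^{q-65e})=O^*(2^{q-35e})$ steps per round. The total is $O^*(2^{q+24e})$.
\end{proof}

\subsection{Proof of the main theorem}

Put $v=q+27e$. We construct a machine $Q$ whose description consists of $s,e,D$
and the number $c$ of candidates. By Theorem~\ref{census}b, $c$ can be written
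with $2e$ digits.

At the first $n_v$ positions, $Q$ returns the digits of $[\beta]_v$. The next
positions are divided into $2^{100e}$ consecutive \emph{zones} of $28e+1$
positions, numbered $j=0,1,\dots$\,. Beyond the zones $Q$ returns $0$. When asked
about a position in zone $j$, it computes the contents of the whole zone as
follows.
\begin{enumerate}
\item Let $u$ be $j$ written with $100e$ digits. Produce $H_u$ and shorten it by
Theorem~\ref{short}.
\item Cut the resulting words into rows of length $N$. Using $\beta_{2e}$ and $A$,
select the rows that are candidates. If fewer than $c$ distinct candidates are
found, the zone \emph{fails} and is filled with zeroes.
\item Otherwise the zone \emph{succeeds}. All the candidates have been found, and
$\beta$ is one of them by Theorem~\ref{census}a. While two distinct candidates
remain, compute the digit of $\beta$ at a position where they differ, and discard
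the one that is wrong. The word that remains is $\beta$.
\item Find the first word $r$ of length $28e$ such that $A$ rejects
\[ x(j,r)=[\beta]_v\;0^{\,j(28e+1)}\;r. \]
Fill the zone with $r$ followed by the end mark $*$.
\end{enumerate}

The word $r$ exists. Indeed, the zones occupy fewer than $2^{101e}$ positions, so
by \eqref{room} every $x(j,r)$ is a $v$-word. If it is accepted, its complexity is
at most $v+e=q+28e$. It extends $\beta=\beta_{28e}$, so by Theorem~\ref{diag}b this
happens for fewer than $2^{28e}$ words $r$.

Step 1 takes time $O^*(2^{q+24e})$. Steps 2 and 3 compute $O^*(2^{2e})$ digits of
$\beta$ and make $O^*(2^{2e})$ tests. Step 4 makes at most $2^{28e}$ tests. So $Q$
answers at every position of $[\beta]_v$ and of the zones in time
$O^*(2^{q+24e})$.

At least one zone succeeds. By Theorem~\ref{lists} some $H_u$ contains $m$, by
Theorem~\ref{short} the shortened list still contains it, and by
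Theorem~\ref{census}b its rows include all $c$ candidates.

Let $j$ be the first zone that succeeds, and let $r$ be the word found in it. The
symbols returned by $Q$ are those of $[\beta]_v$, then the zeroes of the $j$ failed
zones, then $r$, then the end mark. Thus $Q$ describes $x(j,r)$. By \eqref{rule},
\[ \Kt(x(j,r))\le2e+(q+24e)+e=v. \]
By \eqref{test}, $A$ accepts $x(j,r)$. But $r$ was chosen so that $A$ rejects it.
This contradiction proves Theorem~\ref{main}. \qed

\begin{rem} The machines $U$ and $A$ were used only as subroutines. So the proof
remains valid if all machines are given the same oracle, or if all of them are
random access machines with logarithmic cost. \end{rem}

\section{Whole-Word Complexity}

Let $\Kt'_M(x)$ be the least value of $l(d)+\lceil\log t\rceil$ such that $M(d)$
outputs all of $x$ and halts within $t$ steps. In this section, efficiency and
$k$-programs refer to $\Kt'$, and $U$ denotes a new machine. As usual, the query
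tape of an oracle machine is erased after each question. The next theorem shows
that no argument valid with every oracle can prove Theorem~\ref{main}, for all
efficient machines, with $\Kt'$ in place of $\Kt$.

\begin{thr} There are an oracle and an oracle machine $U$ such that, relative to
this oracle, $U$ is efficient and $\Kt'_U$ is computable in polynomial
time.\footnote
 {The idea of fixing the values by stages, as programs ask for them, comes from
 \cite{RS}. Here the values are exact, but the machine is specially chosen, and
 its slowdown is a power of $l(d)+\log t$.}
\end{thr}

\begin{proof} I. \emph{The machine.} Let $V$ be a machine that is efficient with
every oracle, and let $k_0$ be a large constant. On input $0p$, the machine $U$
imitates $V(p)$, pausing for about $(l(p)+\log i+c_1)^{14}$ steps before the $i$-th
step. This keeps $U$ efficient. If the constant $c_1$ is large enough, a
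$k$-program $0p$ performs at most $2^{k-l(p)}/k^{13}$ steps of $V$ when $k\ge k_0$,
and none when $k<k_0$.

A \emph{cell} is a triple of integers $(k,\nu,j)$ with $k\ge k_0$, $\nu\ge0$ and
$1\le j\le2^{k-\nu}/k^{10}$. Encode it by the word $d$ consisting of the digit $1$,
self-delimiting codes of $k$ and $\nu$, and the number $j$. Then
$l(d)\le k-\nu-5\log k$. On input $d$, the machine $U$ asks the oracle for the $2k$
digits of a \emph{key} kept in the cell, padding each question to length at least
$2^\nu$. If the key is not zero, $U$ asks, by questions of length $O(k)$, for the
symbols of a word of length at most $2^\nu$ kept under this key, and outputs that
word. This takes $O(2^\nu k^4)$ steps, while $2^{k-l(d)}\ge2^\nu k^5$. The machine
uses a clock to halt at a time $t$ with $l(d)+\lceil\log t\rceil=k$. On a zero key,
and on all other inputs, it does not halt.

II. \emph{The oracle.} Besides the questions about cells and keys, the oracle
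answers questions ``is $f(x)\le i$?'' about a function $f$ that we define by
stages $k=k_0,k_0+1,\dots$\,. At stage $k$ run all $k$-programs $0p$. Whenever a
word $x$ with $f(x)$ still undefined is output, or occurs in a question about
$f$, put $f(x)=k$. Whenever a question concerns a cell or key that is still
unassigned, declare it empty forever; an empty cell holds the zero key. Thus
every answer given is final.

Stages up to $k$ perform $O(2^k/k^{12})$ steps of $V$ in all. Let $\nu(x)$ be the
least $\nu\ge0$ with $l(x)\le2^\nu$, and fix $\nu$. Writing a word with
$\nu(x)=\nu$, or a question about a cell $(k,\nu,j)$, takes at least $2^{\nu-1}$
steps. So the number of such words with $f(x)=k$, plus the number of cells
$(k,\nu,j)$ declared empty so far, is $O(2^{k-\nu}/k^{12})$. As $k_0$ is large, this
integer does not exceed $2^{k-\nu}/k^{10}$. Also, only $O(2^k)$ of the $2^{2k}$ keys
have been mentioned. We can therefore end the stage by storing each $x$ with
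$f(x)=k$ under a new nonzero key, and putting this key in an unassigned cell
$(k,\nu(x),j)$. All other cells with this $k$, and all other keys of length $2k$,
are declared empty.

The oracle answers according to the final assignments, with $f(x)=\infty$ if
$f(x)$ is never defined.

III. \emph{The equality $f=\Kt'_U$.} If $f(x)=k$, the cell assigned to $x$ shows
that $\Kt'_U(x)\le k$. Conversely, let a $k$-program output $x$. If it has the form
$0p$, then it output $x$ at stage $k$, so $f(x)\le k$. If it encodes a cell
$(k',\nu,j)$, then $f(x)=k'\le k$. Hence $f=\Kt'_U$. Since
$\Kt'_U(x)=O(l(x)+1)$, its value is found by $O(l(x)+1)$ questions about $f$.
\end{proof}

\end{document}
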